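\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\bL}{\overline{\mathcal L}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\Sym}{Sym}

\title{Hyperlogarithms are single integrals of products of logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $n\geq 1$, a hyperlogarithm of weight $n$, regarded as a function of its variable and of all its singular points, is locally the sum of a polynomial in logarithms and of one definite integral with an elementary integrand. The integrand is a linear combination of forms $\Log^p(f)\,d\Log(g)$, with $f,g$ algebraic and $p\leq n-1$. The same holds for products of hyperlogarithms, and for all iterated integrals of logarithmic forms on Zariski open subsets of affine space. The proof treats all weights at once. It rests on the quasi-shuffle and duplication identities and on a filtration by the number of consecutive equal arguments. The result extends to all multiple polylogarithms the familiar integral formula for the classical ones.
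\end{abstract}

\maketitle

\section{Introduction}

\subsection{Polylogarithms as single integrals}
The polylogarithm $\Li_n(x)=\sum_{m\geq1}x^m/m^n$ arises from rational functions by $n$ successive integrations. One integration is nevertheless enough, if logarithms are allowed in the integrand:
\begin{equation}\label{E:classical}
\Li_n(x)=\frac{(-1)^n}{(n-1)!}\int_0^1\Log^{n-1}(t)\;d\Log(1-xt).
\end{equation}
Kummer \cite{Kummer} worked with integrals of this kind when he found functional equations up to weight~5. Nielsen's generalized polylogarithms \cite{Kolbig} are defined by similar formulas, and so are the Taylor coefficients of Lauricella's functions with respect to their exponents \cite{BD}.

Integrals of products of logarithms look very special among iterated integrals. A product of logarithms is a completely symmetrized iterated integral, so these integrals only see the metabelian quotient of the fundamental group of the curve on which one integrates.

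\subsection{Hyperlogarithms}
The general \emph{hyperlogarithm of weight $n$} is
$$
I(a_0;a_1,\ldots,a_n;a_{n+1})=\int_{a_0}^{a_{n+1}} I(a_0;a_1,\ldots,a_{n-1};z)\,\frac{dz}{z-a_n},
\qquad I(a_0;a_1)=1,
$$
with the usual regularization in the divergent cases. Up to a change of variables, these functions of $a_0,\ldots,a_{n+1}$ include all the \emph{multiple polylogarithms}
$$
\Li_{n_1,\ldots,n_r}(x_1,\ldots,x_r)=\sum_{0<m_1<\cdots<m_r}\frac{x_1^{m_1}\cdots x_r^{m_r}}{m_1^{n_1}\cdots m_r^{n_r}},
$$
where $r$ is called the \emph{depth}. Hyperlogarithms satisfy many functional identities. The starting point of this work is the family found by Castravet and Pirio \cite{CP}, which extends Abel's five-term relation up to weight 6 and involves completely \emph{anti}symmetrized hyperlogarithms.

One of the main purposes of such identities is to reduce hyperlogarithms to simpler functions. Up to weight 3, the classical polylogarithms suffice. In weight 4 they no longer do (see \cite[\S1.3]{Rudenko} for the history). The main general reductions known so far are the following.
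\begin{itemize}
\item Modulo products, depth $\lfloor n/2\rfloor$ suffices in weight $n$ (Rudenko \cite{Rudenko}).
\item In depth $r$, the function $\Li_{n-r+1,1,\ldots,1}$ suffices, modulo products and lower depth. This is due to Charlton, Gangl, Radchenko and Rudenko \cite{CGRR} for $r=2$, and to Charlton, Radchenko and Rudenko \cite{CRR} in general. For $r=2$ it yields single integrals of products of logarithms, modulo products.
\item In the computation of Feynman integrals, two or three integrations are routinely merged into one \cite{CHH,LMMXXZ}. The weight of the functions left in the integrand still grows with $n$.
\end{itemize}
In all these results, the number of integrations that remain tends to infinity with the weight. We prove that one integration is always enough.

\subsection{Main result: one integration in every weight}
Let $B$ be a smooth irreducible complex algebraic variety, with function field $k$. By a \emph{polylogarithmic function of weight at most $n$} on $B$, we mean a complex linear combination of products, of total weight at most $n$, of hyperlogarithms whose arguments $a_i$ all belong to $k$. Since $B$ may be replaced by a finite cover, algebraic arguments are allowed. A point of $B$ is \emph{general} if it lies outside a proper algebraic subset, which depends on the function.

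\begin{thm}\label{T:main}
Let $F$ be a polylogarithmic function of weight at most $n$ on $B$, with $n\geq1$. Near a general point of $B$, every branch of $F$ can be written
\begin{equation}\tag*{$\mathbf{Int}^n$}
F(x)=R(x)+\int_\sigma\ \sum_{\nu=1}^M c_\nu\,\Log^{p_\nu}\!\big(f_\nu(x,t)\big)\;d_t\Log\big(g_\nu(x,t)\big),
\end{equation}
where
\begin{enumerate}
\item[(i)] $\sigma$ is an arc from $0$ to $1$ in the $t$-plane, independent of $x$, and the integral converges absolutely;
\item[(ii)] the $f_\nu$ and $g_\nu$ are algebraic functions of $(x,t)$, holomorphic and non-zero along the interior of $\sigma$;
\item[(iii)] $c_\nu\in\CC$ and $0\leq p_\nu\leq n-1$;
\item[(iv)] $R$ is a polynomial of degree at most $n$ in logarithms of algebraic functions of $x$.
\end{enumerate}
\end{thm}

\begin{cor}\label{C:chen}
The same conclusion holds for every homotopy invariant iterated integral of length at most $n$ of forms $d\Log(f)$, with $f$ rational, on a Zariski open subset of $\CC^m$.
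\end{cor}

Some remarks on these statements:
\begin{itemize}
\item Nothing is taken modulo products. For instance, $\Li_2(x_1)\cdots\Li_2(x_m)$ is a single integral of an elementary function, for every $m$.
\item By the theorem of B\"ohm and Rudenko \cite[\S1.3]{Rudenko}, volumes of hyperbolic orthoschemes of any dimension are expressed by multiple polylogarithms with algebraic arguments. Theorem~\ref{T:main} applies to these expressions, and replaces the repeated integration of Schl\"afli's formula by a single one.
\item There is a variant without the term $R$, in which $\sigma$ is replaced by a closed contour of Pochhammer type (Proposition~\ref{P:closed}). There, all the algebraic functions are obtained from $k(t)$ by extracting square roots.
\item The algebraic input, Theorem~\ref{T:H2}, is the vanishing of a second cohomology group which is predicted by Goncharov's freeness conjecture \cite{G95}. In \cite{CGRR}, this vanishing is deduced from the depth one case of Goncharov's depth conjecture, which is open. Our proof is unconditional. From \cite{CGRR} we borrow the idea of separating weights by distribution relations and a Vandermonde determinant. The use of the quasi-shuffle algebra for hyperlogarithms with leading zeros comes from \cite{Rudenko}.
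\item We do not prove the depth conjecture, and we obtain no new functional equation for the classical polylogarithms. See \S\ref{SS:limits} for the other limits of the method.
\end{itemize}

\subsection{Structure of the paper}
In \S\ref{S:prelim} we set up the calculus of symbols and derive the two families of functional identities that we need. Theorem~\ref{T:main} is proved in \S\ref{S:proof}: we first establish the vanishing theorem, then use it to construct the integrand, and finally integrate. In \S\ref{S:explicit} we write down a representation $\mathbf{Int}^4$ explicitly.

\section{Preliminaries}\label{S:prelim}

Vector spaces and tensor products are over $\QQ$ unless otherwise stated. Let $K$ be a field containing $\CC$ and put $V=(K^*/\CC^*)\otimes\QQ$. We denote by $[a]\in V$ the class of $a\in K^*$, and we set $[0]=0$. The notation $0^j$ stands for a string of $j$ zeros.

\subsection{Symbols}\label{SS:symbols}
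Let $T(V)=\bigoplus_{n\geq 0}V^{\otimes n}$ be the Hopf algebra with the shuffle product, the deconcatenation coproduct $\Delta\xi=\sum\xi'\otimes\xi''$ and the counit $\varepsilon$. Its grading is called the weight. Let
$$
\pi:T(V)\longrightarrow\coLie(V)=T(V)_{>0}\big/\,T(V)_{>0}^2
$$
be the projection, with $\pi(1)=0$. The target is the cofree Lie coalgebra on $V$. Its cobracket $\delta\pi(\xi)=\sum\pi(\xi')\wedge\pi(\xi'')$ is injective in weights $\geq2$.

The \emph{symbol} of a hyperlogarithm with arguments in $K$ is defined by $S(a_0;a_1)=1$ and
$$
S(a_0;a_1,\ldots,a_n;a_{n+1})=\sum_{i=1}^nS(a_0;\ldots,\widehat{a_i},\ldots;a_{n+1})\otimes\big([a_{i+1}-a_i]-[a_i-a_{i-1}]\big).
$$
We use the following standard facts (see \cite[\S2]{G01}, \cite{G05} and \cite{DGR}).

\begin{enumerate}
\item[(1).] The differential of $I(a_0;\ldots;a_{n+1})$ is given by the same formula, with $I$ in place of $S$ and $d\Log(a)$ in place of $[a]$, where $d\Log(0)=0$. A polynomial identity with rational coefficients between hyperlogarithms which is homogeneous for the weight implies the same identity between their symbols.
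\smallskip
\item[(2).] For $v\subset u\subset\{1,\ldots,n\}$, the indices in $v$ cut the sequence $(a_0,(a_i)_{i\in u},a_{n+1})$ into $|v|+1$ segments, two consecutive ones having a common endpoint. Let $h_{uv}$ be the product of the symbols of these segments, and put $h_{uv}=0$ if $v\not\subset u$. Goncharov's coproduct formula says that
\begin{equation}\label{E:matrix}
\Delta h_{uv}=\sum_l h_{lv}\otimes h_{ul},\qquad \varepsilon(h_{uv})=\delta_{uv}.
\end{equation}
\item[(3).] Let $y_1,\ldots,y_r$ be independent variables, $z_r=1$ and $z_{i-1}=z_i/y_i$. The coefficient of $s^j$ in
\begin{equation}\label{E:series}
\sum_{0<m_1<\cdots<m_r}\frac{y_1^{m_1}\cdots y_r^{m_r}}{(m_1+s)^{n_1}\cdots(m_r+s)^{n_r}}
\end{equation}
is $(-1)^rI(0;0^j,z_0,0^{n_1-1},\ldots,z_{r-1},0^{n_r-1};z_r)$. For $j=0$ this is the integral formula for $\Li_{n_1,\ldots,n_r}$. The general case follows from the shuffle product and $I(0;0;1)=0$.
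\end{enumerate}

When $k\subset K$, we let $\cH\subset T(V)$ be the subalgebra generated by the symbols with arguments in $k$. By (2) it is a Hopf subalgebra. For $\xi\in\cH$, let $\omega(\xi)$ be the rational $1$-form on $B$ obtained by applying $d\Log$ to the weight one component of $\xi$. By (1), the hyperlogarithms $F_u$ attached to the subsets $u$ satisfy
\begin{equation}\label{E:system}
dF_u=\sum_v\omega(h_{uv})\,F_v .
\end{equation}
Taking tensor products and direct sums of such systems, we obtain:
\begin{enumerate}
\item[(4).] Every polylogarithmic function of weight at most $n$ on $B$ is a linear combination of the components of a solution of a finite system \eqref{E:system}, in which the $h_{uv}\in\cH$ have weight at most $n$ and satisfy \eqref{E:matrix}.
\end{enumerate}

\subsection{Correlators}
Modulo products, it is convenient to use Goncharov's correlators (see \cite[\S1.2 and \S2.1]{CMRR}). They are the elements $\Cor(a_0,\ldots,a_n)\in\coLie(V)$ of weight $n$ determined by $\Cor(a_0,a_1)=[a_1-a_0]$ and
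\begin{equation}\label{E:cobracket}
\delta\Cor(a_0,\ldots,a_n)=\sum_{p=0}^n\sum_{i=1}^{n-1}\Cor(a_p,\ldots,a_{p+i})\wedge\Cor(a_p,a_{p+i+1},\ldots,a_{p+n}),
\end{equation}
with indices modulo $n+1$. Place the $a_i$ at the vertices of a polygon. A term of \eqref{E:cobracket} then corresponds to a \emph{cut}, from a vertex to a side not containing it. Correlators are invariant under cyclic permutations and translations, and
\begin{equation}\label{E:SCor}
\pi S(a_0;a_1,\ldots,a_n;a_{n+1})=\Cor(a_1,\ldots,a_{n+1})-\Cor(a_0,\ldots,a_n).
\end{equation}
They span a graded Lie subcoalgebra $\cL\subset\coLie(V)$ with $\cL_1=V$, and $\pi(\cH)\subset\cL$.

When the $a_i$ are independent variables, the $[a_i-a_j]$ with $i<j$ are linearly independent. We may therefore replace them by arbitrary vectors $\lambda_{ij}=\lambda_{ji}$ of $V$. We denote the result by $\Cor_\lambda$. It satisfies the analogue of \eqref{E:cobracket}. The next lemma, which follows \cite[\S2]{CMRR}, takes care of coinciding arguments.

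\begin{lem}\label{L:special}
{\rm 1.} Assume that $a_0,\ldots,a_n\in K$ are not all equal, and that $\lambda_{ij}=[a_i-a_j]$ whenever $a_i\neq a_j$. Then $\Cor_\lambda=\Cor(a_0,\ldots,a_n)$.

{\rm 2.} In weight $n\geq2$, correlators are invariant under $a_i\mapsto ba_i$ for $b\in K^*$, and $\Cor(a,0^n)=0$.
\end{lem}

\begin{proof}
We argue by induction on $n$ and compare cobrackets. Part 1 is clear for $n=1$. A factor whose arguments $a_p,\ldots,a_q$ are all equal occurs in two terms of \eqref{E:cobracket}, once on each side of the wedge. The complementary factors retain $a_p$ and $a_q$ respectively. They are equal by induction, so the two terms cancel. The induction hypothesis applies to both factors of every other term.

For part 2, note that for $n\geq2$ the weight one factors of \eqref{E:cobracket} can be grouped into differences $\lambda_{i,i+1}-\lambda_{i-1,i}$. By induction, $\Cor_\lambda$ is thus unchanged when $[b]$ is added to all the $\lambda_{ij}$, and part 1 gives the invariance. Finally, $\Cor(1,0^n)$ and $\Cor(0^{n+1})$ vanish because all their $\lambda_{ij}$ do.
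\end{proof}

\subsection{Two families of functional identities}
A \emph{letter} is a pair $(x,n)$ with $x\in K^*$ and $n\geq1$. The \emph{size} of a word $w=(x_1,n_1)\cdots(x_r,n_r)$ is $|w|=n_1+\cdots+n_r$. Let $A$ be the vector space with basis the words. Put $(x,n)\diamond(x',n')=(xx',n+n')$ and define the quasi-shuffle product by
$$
(au)*(bv)=a(u*bv)+b(au*v)+(a\diamond b)(u*v)
$$
for letters $a,b$ and words $u,v$, the empty word being the unit. With deconcatenation, $A$ is a commutative Hopf algebra, graded by the size.

For $w$ as above with $r\geq 1$, choose $z_0,\ldots,z_r\in K^*$ with $z_i/z_{i-1}=x_i$. For $j\geq1$, put
\begin{equation}\label{E:ell}
\begin{split}
\ell_j(w)=(-1)^{r+1}\Big(&\Cor(0^j,z_0,0^{n_1-1},\ldots,z_{r-1},0^{n_r-1},z_r)\\
&-\Cor(0^{j+1},z_0,0^{n_1-1},\ldots,z_{r-1},0^{n_r-1})\Big).
\end{split}
\end{equation}
This element of $\cL_{|w|+j}$ does not depend on the choice of $z_0$, by Lemma~\ref{L:special}. We extend $\ell_j$ linearly. If $K$ is quadratically closed, we also define a size-preserving linear map
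$$
U(w)=2^{|w|-r}\sum_{y_1^2=x_1,\ldots,\,y_r^2=x_r}(y_1,n_1)\cdots(y_r,n_r).
$$

\begin{prop}\label{P:relations}
Let $K$ be quadratically closed. For non-empty words $u,v,w$ and $j\geq1$, one has
$$
\ell_j(u*v)=0\qquad\text{and}\qquad\ell_j(Uw)=2^{-j}\,\ell_j(w).
$$
\end{prop}

\begin{proof}
Assume first that the entries of $u$ and $v$, respectively the square roots of those of $w$, are independent variables $y_i$. Denote by $Z(w\,|\,s)$ the series \eqref{E:series} attached to a word. Multiplying series, respectively keeping only the even $m_i$, gives
$$
Z(u*v\,|\,s)=Z(u\,|\,s)\,Z(v\,|\,s),\qquad Z(Uw\,|\,s)=Z(w\,|\,s/2).
$$
Take the coefficient of $s^j$, pass to symbols and apply $\pi$. By (1), (3) and \eqref{E:SCor}, this proves both identities over $\CC(y_1,y_2,\ldots)$.

We now substitute arbitrary elements of $K^*$ for the $y_i$. Let $W\subset(\CC(y_1,y_2,\ldots)^*/\CC^*)\otimes\QQ$ be the subspace with the following basis: the $[y_i]$, and the $[1-\zeta y^\beta]$, where $\zeta$ is a root of unity and $\beta$ is a primitive integer vector whose first non-zero coordinate is positive. Every non-zero difference of two arguments of a correlator in our identities is, up to a constant, a Laurent monomial times a product of such binomials. Define a linear map $W\to V$ by making the substitution in each basis vector, with $[0]=0$. If a difference of arguments remains non-zero after substitution, so does each of its factors, and its class is therefore sent to the class of its value. By Lemma~\ref{L:special}.1, the induced map $\coLie(W)\to\coLie(V)$ sends each correlator to the correlator of the substituted arguments.
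\end{proof}

\subsection{Quotients of cofree Lie coalgebras}
For a Lie coalgebra $C$, we denote by $H^i(C)$ the cohomology of the exterior algebra $\bigwedge^\bullet C$ with respect to the derivation that extends $-\delta$. Let $Q=A_{>0}/(A_{>0}*A_{>0})$ be the Lie coalgebra of indecomposables of $A$.

\begin{lem}\label{L:SW}
If $C$ is a graded quotient of the Lie coalgebra $Q$, then $H^2(C)=0$.
\end{lem}

\begin{proof}
Let $E$ be the span of the letters. Hoffman's exponential map is an isomorphism of graded Hopf algebras from the shuffle algebra $T(E)$ onto $A$ \cite{Hoffman,HI}. Hence $Q\simeq\coLie(E)$, and $C$ is the directed union of the images $C_0$ of the $\coLie(E_0)$, where $E_0$ is spanned by finitely many letters. The graded pieces of $C_0$ are finite-dimensional, and its graded dual is a Lie subalgebra of a free Lie algebra. By the Shirshov--Witt theorem \cite[Chap.~2]{Reutenauer}, such a subalgebra is free, so its second homology vanishes. Thus $H^2(C_0)=0$, and cohomology commutes with directed unions.
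\end{proof}

\section{The representation $\mathbf{Int}^n$}\label{S:proof}

From now on, $K$ is the quadratic closure of $k(t)$. Let $\bL=\cL/\cL_1$. Its cobracket $\overline\delta$ is obtained by discarding the terms of \eqref{E:cobracket} that have a factor of weight one. The algebraic core of the paper is the following statement.

\begin{thm}\label{T:H2}
One has $H^2(\bL)=0$.
\end{thm}

We prove it in \S\ref{SS:filtration} and \S\ref{SS:H2}, and then deduce Theorem~\ref{T:main}.

\subsection{}\label{SS:filtration}
For $j\geq1$, let $\cF^j\subset\bL$ be the span of the correlators having $j$ cyclically consecutive equal arguments. Then $\cF^1=\bL$, and $\cF^n$ vanishes in weight $n$ by Lemma~\ref{L:special}.2. For $d,j\geq1$, let $G_{d,j}$ be the part of weight $d+j$ of $\cF^j/\cF^{j+1}$, and put $G=\bigoplus G_{d,j}$.

The second correlator in \eqref{E:ell} lies in $\cF^{j+1}$. Hence the class $c_j(w)\in G_{|w|,j}$ of $\ell_j(w)$ is that of $(-1)^{r+1}$ times the first one.

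\begin{lem}\label{L:graded}
{\rm 1.} The space $G_{d,j}$ is spanned by the $c_j(w)$ with $|w|=d$.

{\rm 2.} The cobracket $\overline\delta$ respects the filtration, and the induced cobracket on $G$ is
\begin{equation}\label{E:deconc}
\overline\delta\,c_j(w)=\sum_{w=w'w''}\ \sum_{j'+j''=j}c_{j'}(w')\wedge c_{j''}(w''),
\end{equation}
where $w',w''$ are non-empty and $j',j''\geq1$.
\end{lem}

\begin{proof}
After a translation and a rotation, a generator of $\cF^j$ of weight $d+j$ reads $\Cor(0^j,b_0,\ldots,b_d)$. If $b_0$ or $b_d$ vanishes, it lies in $\cF^{j+1}$. Otherwise it is the first correlator in \eqref{E:ell} for a word $w$ of size $d$, the $z_i$ being the non-zero $b_p$. This proves part 1.

Let us call \emph{block} the $j$ initial zeros, and \emph{inner side} a side of the polygon that joins two vertices of the block. A cut is \emph{negligible} if its term lies in some $\cF^{j'}\wedge\cF^{j''}$ with $j'+j''>j$. There are four kinds of cuts.
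\begin{itemize}
\item[(a)] The vertex is in the block and the side is not inner. The two factors share the block, the vertex being counted twice. The cut is negligible.
\item[(b)] The vertex is outside the block and the side is not inner. One factor contains the whole block and the other lies in $\cF^1$. The cut is negligible.
\item[(c)] The vertex is in the block and the side is inner. One factor has only zeros as arguments, so the term vanishes.
\item[(d)] The vertex is some $b_p$ and the side is inner. The term is
$$
\Cor(0^{j''},b_p,\ldots,b_d)\wedge\Cor(0^{j'},b_0,\ldots,b_p),\qquad j'+j''=j,\quad j',j''\geq1.
$$
\end{itemize}
In particular, the filtration is respected. Assume now that $b_0b_d\neq0$. A cut of type (d) is negligible if $b_p=0$, and its term vanishes in $\bigwedge^2\bL$ if $p=0$ or $p=d$. The remaining ones have $b_p=z_i$ with $0<i<r$, and correspond to the factorizations $w=w'w''$. The sign $(-1)^{r+1}$ and the exchange of the two factors give \eqref{E:deconc}.
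\end{proof}

It is in case (b) that the quotient by $\cL_1$ matters: every factor that survives in $\bL$ counts for at least one in the filtration.

\subsection{Proof of Theorem~\ref{T:H2}}\label{SS:H2}
Fix $N\geq1$. If $j'+j''>N(d'+d'')$, then $j'>Nd'$ or $j''>Nd''$. It follows that
$$
G^N=G\Big/\bigoplus_{j>Nd}G_{d,j}
$$
is a quotient Lie coalgebra of $G$. Consider the linear map
$$
\varphi:A_{>0}\longrightarrow G^N,\qquad\varphi(w)=\sum_{j=1}^{N|w|}c_j(w).
$$
By Proposition~\ref{P:relations}, it factors through $Q$. By \eqref{E:deconc}, one has
$$
\overline\delta\varphi(w)=\sum_{w=w'w''}\varphi(w')\wedge\varphi(w'')\quad\text{in }\textstyle\bigwedge^2G^N .
$$
So $\varphi:Q\to G^N$ is a morphism of Lie coalgebras. It is graded if $G^N$ is graded by the index $d$.

This morphism is surjective. Indeed, Proposition~\ref{P:relations} gives
$$
\varphi(U^iw)=\sum_{j=1}^{N|w|}2^{-ij}c_j(w)\qquad\text{for } i=0,\ldots,N|w|-1,
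$$
and the Vandermonde matrix $(2^{-ij})$ is invertible. The image thus contains every $c_j(w)$, and we conclude by Lemma~\ref{L:graded}.1.

Lemma~\ref{L:SW} now gives $H^2(G^N)=0$. The complexes $\bigwedge^\bullet G$ and $\bigwedge^\bullet G^N$ are also graded by the weight $d+j$, and they coincide in weights at most $N$. Since $N$ is arbitrary, $H^2(G)=0$. Finally, $\bigwedge^\bullet G$ is the associated graded complex of $\bigwedge^\bullet\bL$ for a filtration which is finite in each weight. Hence $H^2(\bL)=0$. \qed

\subsection{Construction of the integrand}
We adjoin formal logarithms to the complex of $\cL$. Let
$$
\Omega^\bullet=\Sym(V)\otimes\textstyle\bigwedge^\bullet\cL ,
$$
and write $\log v\in\Omega^0$ for the generator of $\Sym(V)$ attached to $v\in V$. We give it weight one. The rules $d(\log v)=v\in\cL_1$ and $d=-\delta$ on $\cL$ make $\Omega^\bullet$ a differential graded algebra, and $d$ preserves the weight.

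\begin{lem}\label{L:Omega}
One has $H^2(\Omega^\bullet)=0$.
\end{lem}

\begin{proof}
Write $\Omega^\bullet=(\Sym(V)\otimes\bigwedge^\bullet V)\otimes\bigwedge^\bullet\cL_{\geq2}$ and filter by the weight of the last factor. The terms of $\delta$ having a factor in $\cL_1$ lower this weight, and all the other terms of $d$ preserve it. The associated graded complex is therefore the tensor product of $\bigwedge^\bullet\bL$ with the polynomial de Rham complex $\Sym(V)\otimes\bigwedge^\bullet V$. The cohomology of the latter is $\QQ$, in degree zero. The filtration is finite in each total weight, so the lemma follows from Theorem~\ref{T:H2}.
\end{proof}

By \eqref{E:cobracket}, $\delta\Cor(0,1,t)=[t]\wedge[1-t]$. Hence
$$
\alpha_0=(\log[t])\,[1-t]+\Cor(0,1,t)\in\Omega^1
$$
is closed. It is the formal counterpart of the form $\Log(t)\,d\Log(1-t)$.

\begin{prop}\label{P:alpha}
There is a linear map $\alpha:\cH\to\Omega^1$, raising the weight by $2$, such that $\alpha(1)=\alpha_0$ and
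\begin{equation}\label{E:alpha}
d\alpha(\xi)=\sum\pi(\xi'')\wedge\alpha(\xi')\qquad\text{for all }\xi\in\cH.
\end{equation}
\end{prop}

\begin{proof}
We define $\alpha$ on a homogeneous basis, by induction on the weight. As $\pi(1)=0$, the right-hand side of \eqref{E:alpha} only involves values of $\alpha$ that are already defined. If $\sum\xi_1\otimes\xi_2\otimes\xi_3$ is the iterated coproduct of $\xi$, its differential is
$$
-\sum\pi(\xi_2)\wedge\pi(\xi_3)\wedge\alpha(\xi_1)-\sum\pi(\xi_3)\wedge\pi(\xi_2)\wedge\alpha(\xi_1)=0.
$$
By Lemma~\ref{L:Omega} it has a primitive of the same weight, which we take as $\alpha(\xi)$.
\end{proof}

\subsection{Integration over a closed contour}\label{SS:closed}
Let $F$ be as in Theorem~\ref{T:main}, and let $(h_{uv})$ be a matrix attached to it by \S\ref{SS:symbols}.(4). Choose a finite-dimensional graded subcoalgebra $C\subset\cH$, concentrated in weights at most $n$, which contains all the $h_{uv}$. Then choose a finite-dimensional subspace $V_0\subset V$ such that $C\subset T(V_0)$ and such that $\alpha(C)$ lies in the differential subalgebra
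$$
\Omega_0^\bullet=\Sym(V_0)\otimes\textstyle\bigwedge^\bullet\big(\cL\cap\coLie(V_0)\big).
$$
Let $[u_1],\ldots,[u_q]$ be a basis of $V_0$, with $u_i\in K^*$, $u_1=t$ and $u_2=1-t$.

After shrinking $B$, there is a hypersurface $D\subset B\times\CC$, containing $\{t=0\}$ and $\{t=1\}$, such that the $u_i$ are invertible regular functions on a finite \'etale cover of its complement. We take $x_0\in B$ general, so that:
\begin{itemize}
\item the fiber $D_{x_0}$ is finite;
\item no other component of $D$ passes through $(x_0,0)$ or $(x_0,1)$;
\item the forms $\omega(\xi)$, for $\xi\in C$, are regular at $x_0$.
\end{itemize}
Let $\sigma$ be a smooth simple arc from $0$ to $1$ whose interior avoids $D_{x_0}$, and which coincides with the segment $[0,1]$ near its ends. Fix an interior point $t_0$ of $\sigma$, a point of the cover above $(x_0,t_0)$, and branches of the $\Log(u_i)$ at that point.

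Define a morphism of algebras $\rho$, from $\Omega_0^\bullet$ to germs of holomorphic forms, by
$$
\rho(\log[u_i])=\Log(u_i),\qquad\rho([u_i])=d\Log(u_i),\qquad\rho=0\ \text{ on }\cL_{\geq2}\cap\coLie(V_0).
$$
It commutes with $d$. Indeed, the cobracket of an element of $\cL_2$ is a combination of terms $[a]\wedge[1-a]$, and $d\Log(a)\wedge d\Log(1-a)=0$. In weight at least 3, every term of the cobracket has a factor in $\cL_{\geq2}$.

For $\xi\in C$, the form $\beta(\xi)=\rho(\alpha(\xi))$ is therefore of the type
\begin{equation}\label{E:type}
\sum_{i=1}^qP_i\big(\Log(u_1),\ldots,\Log(u_q)\big)\,d\Log(u_i),\qquad\deg P_i\leq n+1,
\end{equation}
and we have
\begin{equation}\label{E:beta}
\beta(1)=\Log(t)\,d\Log(1-t),\qquad d\beta(\xi)=\sum\omega(\xi'')\wedge\beta(\xi').
\end{equation}

Let $e\geq1$ be a multiple of the order of the monodromy group of the cover. For $i=0,1$, let $\gamma_i$ be the loop which follows $\sigma$ from $t_0$ to a point near $i$, turns $e$ times around $i$ and comes back. Continuation along $\gamma_i$ fixes the $u_l$ and adds constants to their logarithms. It thus acts on forms of type \eqref{E:type} by a translation $T_i$ of the variables of the polynomials. As $T_0$ and $T_1$ commute, all such forms are single-valued along the commutator
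$$
\Gamma=\gamma_0\,\gamma_1\,\gamma_0^{-1}\gamma_1^{-1},
$$
in which $\gamma_0$ is traversed first. For any of them,
\begin{equation}\label{E:commutator}
\oint_\Gamma\beta=\int_{\gamma_1}(T_0-1)\beta-\int_{\gamma_0}(T_1-1)\beta .
\end{equation}
Here and below, integrals are taken in $t$, with $x$ fixed in a small ball around $x_0$.

\begin{prop}\label{P:closed}
Every branch of $F$ at $x_0$ equals $\oint_\Gamma\beta$ for some form $\beta$ of type \eqref{E:type} with complex coefficients.
\end{prop}

\begin{proof}
For $\xi\in C$, put $\Pi(\xi)=\oint_\Gamma\beta(\xi)$, a holomorphic germ at $x_0$. Pull \eqref{E:beta} back to the product of the ball with the circle parametrizing $\Gamma$, and integrate over the circle. There is no boundary term, and the forms $\omega(\xi'')$ do not depend on $t$. We get
\begin{equation}\label{E:period}
d\,\Pi(\xi)=\sum\Pi(\xi')\,\omega(\xi'').
\end{equation}
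Moreover, $\Pi(1)=(2\pi i e)^2\neq0$ by \eqref{E:commutator}.

Let $\chi:C\to\CC$ be the value of $\Pi$ at $x_0$. Since $C$ is a connected graded coalgebra and $\chi(1)\neq0$, the functional $\chi$ has an inverse $\chi^{-1}$ for the convolution product. Put
$$
\Psi(\xi)=\sum\chi^{-1}(\xi')\,\Pi(\xi'').
$$
By coassociativity, $\Psi$ also satisfies \eqref{E:period}, and its value at $x_0$ is $\varepsilon$. By \eqref{E:matrix}, the matrix $(\Psi(h_{uv}))$ is then the fundamental solution of \eqref{E:system} which equals the identity at $x_0$. Every solution of \eqref{E:system} therefore satisfies $F_u=\sum_v\Psi(h_{uv})F_v(x_0)$. Hence every branch of $F$ is a complex linear combination of the $\Pi(\xi)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{T:main} and Corollary~\ref{C:chen}}
We shrink $\Gamma$ onto $\sigma$. Let $\beta$ be given by Proposition~\ref{P:closed} and put
$$
\eta=-(T_0-1)(T_1-1)\beta .
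$$
Each operator $T_i-1$ lowers the degree of polynomials, so the coefficients of $\eta$ have degree at most $n-1$ in the logarithms. Let $\sigma_\epsilon$ be the part of $\sigma$ between $\epsilon$ and $1-\epsilon$, and let $\kappa_i$ be the circle of radius $\epsilon$ around $i$, traversed $e$ times. Formula \eqref{E:commutator} becomes
\begin{equation}\label{E:shrink}
F=\int_{\sigma_\epsilon}\eta+\int_{\kappa_1}(T_0-1)\beta-\int_{\kappa_0}(T_1-1)\beta .
\end{equation}

By the choice of $x_0$, near $(x_0,0)$ one has
$$
u_l=b_l(x)\,t^{m_l}\big(1+O(|t|^{1/e})\big),
$$
with $m_l\in\QQ$ and with $b_l$ algebraic, holomorphic and non-zero. So for fixed $x$, a form of type \eqref{E:type} is the sum of a \emph{principal part} at $0$ and of a remainder which is $O(|t|^{\theta-1})\,dt$ for some $\theta>0$. The principal part is $d\Log(t)$ times a polynomial in $\Log(t)$ and the $\Log(b_l)$, whose degree is at most that of the coefficients of the form. The same holds at $t=1$, with $1-t$ in place of $t$ and with other algebraic functions $b'_l$.

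Let $\eta_0$ and $\eta_1$ be the two principal parts of $\eta$, continued along $\sigma$. Each of them is regular at the other end of $\sigma$, so $\eta-\eta_0-\eta_1$ is absolutely integrable on $\sigma$. Consider the integrals of $\eta_0$ and $\eta_1$ over $\sigma_\epsilon$, and the last two integrals in \eqref{E:shrink}. Up to terms which tend to zero with $\epsilon$, they are polynomials in $\Log(\epsilon)$, whose coefficients are polynomials of degree at most $n$ in the $\Log(b_l)$ and $\Log(b'_l)$. As $F$ does not depend on $\epsilon$, the positive powers of $\Log(\epsilon)$ cancel. In the limit,
$$
F=R+\int_\sigma(\eta-\eta_0-\eta_1),
$$
with $R$ as in (iv). By polarization, a product of $p$ logarithms of algebraic functions is a linear combination of $p$-th powers of logarithms of algebraic functions. This puts the integrand in the required form and proves Theorem~\ref{T:main}. \qed

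\medskip
For Corollary~\ref{C:chen}, compute the iterated integral along the segment $z\mapsto b+z(x-b)$, where $b$ is the base point. The pull-back of $d\Log(f)$ is an integer combination of forms $dz/(z-a(x))$, where the $a(x)$ are the zeros and poles of $z\mapsto f(b+z(x-b))$. These are rational functions on a finite cover $B$ of a Zariski open subset of $\CC^m$. The iterated integral is thus a linear combination of hyperlogarithms $I(0;a_1,\ldots,a_p;1)$ with $p\leq n$ and $a_i\in\CC(B)$, and Theorem~\ref{T:main} applies. \qed

\subsection{}\label{SS:limits}
Square roots enter the proof only through the operator $U$ in \S\ref{SS:H2}. They are taken of functions that depend on $t$, so the curve on which we integrate may have positive genus. We do not know whether the $f_\nu$ and $g_\nu$ can be chosen rational in $t$. If so, the completely symmetrized hyperlogarithms on $\PP^1$, integrated once more, would generate all the others. Our method also says nothing about those iterated integrals of logarithmic forms on non-rational varieties which are not polylogarithmic, such as the one of \cite{DB}.

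\section{A representation $\mathbf{Int}^4$ in explicit form}\label{S:explicit}

The first product for which Theorem~\ref{T:main} is not obvious is $\Li_2(x)\Li_2(y)$. In this case a formula can be found directly by partial fractions, as in \cite{CGRR}. For $0<|x|,|y|<1$ and $x/y\notin[1,\infty)$, put
\begin{align*}
\Phi(x,y)=\int_0^1\bigg[&\frac12\Log^2(t)\,\big(\Log(1-xt)-\Log(1-y)\big)\,d\Log\Big(1-\frac{xt}{y}\Big)\\
&+\Big(\frac12\Log^2(t)\Log(1-y)+\frac16\Log^3(t)\Big)\,d\Log(1-xt)\bigg],
\end{align*}
with principal branches. Then, whenever $x/y$ is not a positive real number,
\begin{equation}\label{E:explicit}
\Li_2(x)\Li_2(y)=\Phi(x,y)+\Phi(y,x).
\end{equation}

To check this, assume first that $|x|<|y|$ and integrate term by term:
$$
\Phi(x,y)=\Li_{1,3}(y,x/y)-\Li_1(y)\Li_3(x/y)+\Li_1(y)\Li_3(x)+\Li_4(x).
$$
The quasi-shuffle identity for $\Li_1(y)\Li_3(x/y)$ turns this into
$$
\Phi(x,y)=\Li_3(x)\Li_1(y)-\Li_{3,1}(x/y,y)=\sum_{a,b\geq1}x^ay^b\Big(\frac1{a^3b}-\frac1{a^3(a+b)}\Big).
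$$
By analytic continuation, $\Phi$ equals the last series on its whole domain. Identity \eqref{E:explicit} now follows from
$$
\frac1{a^3b}+\frac1{ab^3}-\frac1{a+b}\Big(\frac1{a^3}+\frac1{b^3}\Big)=\frac1{a^2b^2}.
$$

\end{document}
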